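\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\anc}{\operatorname{anc}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\OPT}{\mathrm{opt}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\title{Shortest Paths in a Polygon with Holes and in Planar Graphs\\
using $n^{\eps}$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that shortest paths in the plane can be computed in polynomial time with a work space that is an arbitrarily small power of the input size. Specifically, for any fixed $\eps>0$, given a directed planar graph with $n$ vertices and polynomially bounded non-negative integer weights in read-only memory, the new deterministic algorithm computes an exact shortest path in polynomial time and $O(n^\eps)$ space. The best previous space bound known to us is about $\sqrt n$, even for deciding whether a path exists.

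The same bounds then suffice to find a path in a polygon with holes that is shortest up to a factor of $1+n^{-c}$, for any fixed $c$. They also suffice to compute the exact edit distance of two strings, a problem for which, to our knowledge, no polynomial time algorithm with $n^{1-\Omega(1)}$ space was available.
\end{abstract}

\section{Introduction}

A shortest path algorithm usually remembers something about every place it has visited. This is not an option when the map is large and cannot be written on, and the device reading it has little memory of its own. Har-Peled \cite{hp} showed how to manage in a simple polygon with $n$ vertices: with $m=O(n/\log^2 n)$ words of memory, his algorithm takes $O(n^2/m)$ expected time. Oh and Ahn \cite{oa} later obtained this bound deterministically.

Both algorithms depend on the polygon being simply connected. A chord either separates the source from the target or it does not, so the route is known before any length is measured. Once the polygon has holes there can be exponentially many routes, which can be told apart only by their lengths. This paper is about that case, and about the graph problem behind it.

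\paragraph*{The model.}
The input sits in a read-only array, and the output goes to a write-only stream. Space is the number of writable words, each of $O(\log n)$ bits. For geometric inputs, we assume that the sign of a constant degree polynomial in $O(1)$ coordinates and stored integers can be evaluated in constant time and space. See \cite{bkm} for a survey of geometric algorithms with limited work space.

\paragraph*{The problem.}
We are given a source $s$ and a target $t$, either in a polygon with holes or in a weighted directed planar graph. We want a shortest path from $s$ to $t$, in polynomial time and with as little space as possible.

The second setting contains the first, since the lines spanned by the polygon's vertices form a planar graph that carries the shortest path. However, this graph can have $N=\Theta(n^4)$ vertices, so an algorithm that uses $\sqrt N$ space is of no help.

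\paragraph*{If linear space is available.}
Dijkstra's algorithm solves the graph problem. For polygons with holes, a continuous version of it runs in $O(n\log n)$ time \cite{hs}, and can be implemented in linear space \cite{wang}. In both cases the algorithm stores a wavefront, whose size can be linear.

\paragraph*{If it is not.}
Savitch's algorithm \cite{savitch} uses polylogarithmic space but superpolynomial time. In polynomial time, the best bounds that we know of are the following.
\begin{itemize}[itemsep=0pt]
\item Reachability in directed planar graphs takes $O(n^{1/2+\eps})$ space \cite{inpvw}, improved to $\widetilde O(\sqrt n)$ in \cite{aknw}. Shortest paths take $O(n^{1/2+\eps})$ space \cite{ct-sp}. These algorithms store a planar separator, which accounts for the square root.
\item Reachability is cheaper in special cases: $O(n^{1/4+\eps})$ space for grid graphs \cite{jt}, and $O(n^\eps)$ space for layered planar graphs \cite{ct-layered}.
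\item For exact distances, even a grid whose edges all point right or down has been an obstacle. The longest common subsequence of two strings of length $n$ is such a problem, and its best bound is $n/2^{\Omega(\sqrt{\log n})}$ space \cite{kho}. Much less space suffices for approximating it, or the edit distance \cite{cheng}.
\end{itemize}
We prove that, for every fixed $\eps>0$, each of the following can be done deterministically in polynomial time and $O(n^\eps)$ space.
\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item Computing an exact shortest path in a directed planar graph with non-negative integer weights of $O(\log n)$ bits (Theorem~\ref{thm:main}). This includes directed planar reachability.
\item Computing a path in a polygon with holes that is shortest up to a factor of $1+n^{-c}$, for any fixed $c$ (Theorem~\ref{thm:polygon}).
\item Computing the exact edit distance and longest common subsequence of two strings (Corollary~\ref{cor:edit}).
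\end{enumerate}
The polynomials have high degree, and we do not improve the running time for simple polygons.

\paragraph*{Sketch of the new algorithm.}
A separator with many vertices can still be cheap to handle if it consists of a few short directed paths. Along such a path, the distance from the source is described approximately by a few labels. Separators of this kind are easy to find if the graph is spanned by a shallow directed forest with \emph{few roots}. Unfortunately, building such a forest looks like the problem we started with.

We break this circle by starting from the forest in which every vertex is a root, and shrinking the set of roots in rounds. Let $k$ be a small power of $n$. A search backward from a vertex is stopped as soon as it has met $k$ trees. It thus runs in a subgraph that \emph{is} spanned by a forest with few roots, where the separators are available. If the search ends earlier, it has either found the source or proved that the source is far away. Otherwise, it has found $k$ nearby roots, and a sparse pseudo-random sample of the roots contains one of them. The sample is the next set of roots.

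This approximates distances within a factor of $1+O(1/k)$. We turn the approximation into a potential function and reweight the edges, which keeps the graph planar and shrinks all distances from the source by a power of $k$. Every stage of the algorithm gains such a power, so a constant number of stages suffices. We can therefore recompute the intermediate forests and weights whenever they are needed, and never store them.

\paragraph*{Origins of the tools.}
Querying a decomposition without building it is also how \cite{hp} works. Separators made of tree paths go back to Lipton and Tarjan \cite{lt}. Their use in directed graphs, with a few portals on each path, is due to Thorup \cite{thorup}. Storing a position on each separating path while recursing on the pieces resembles \cite{ct-layered}, and forests with few roots were used for space-bounded planar reachability in \cite{sv}. Shrinking a graph by bounded searches and landmarks is familiar from undirected connectivity \cite{br,nsw}. Reweighting by approximate distances appears in \cite{ks}, and Lemma~\ref{lem:potential} adapts the smoothing argument of Rozho\v n et al.\ \cite{rhmgz}. The main new step is the root reduction of Section~\ref{sec:roots}, in which the separators and the forest are used to construct each other.

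\paragraph*{Paper organization.}
Section~\ref{sec:tools} sets up the accounting of space and the objects that we compute. Section~\ref{sec:walls} describes the decomposition and the approximation algorithm. Section~\ref{sec:exact} gives the exact algorithm and its applications.

\section{Estimators and small space algorithms}
\label{sec:tools}

Let $G=(V,E)$ be a directed graph on $V=\{1,\dots,n\}$ whose underlying undirected graph is planar. There are no loops, and there is at most one edge $uv$ for each ordered pair. Its weight $w(uv)$ is an integer bounded by $n^{c}$, for some constant $c$. The length of a path $\pi$ is $|\pi|$, and the distance from $u$ to $v$ is $d(u,v)$. Connected components always refer to the underlying undirected graph.

Fix $\eps\in(0,1]$, and set
\[
k=\ceil{n^{\eps/5}}\qquad\text{and}\qquad h=\ceil{\log_k n}=O(1/\eps).
\]
We assume that $n$ exceeds a constant depending on $\eps$ and $c$. All hidden constants may depend on $c$, and those in space and size bounds may also depend on $\eps$. Until Section~\ref{sec:approx}, all weights are \emph{positive}.

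\subsection{Recomputing instead of storing}

Large objects are represented by deterministic procedures that answer queries about them. For example, the graph is a procedure that returns $w(uv)$, or reports that $uv$ is not an edge.

Every procedure in this paper obeys the same budget. A single activation holds $O(k^5)$ words, including its arguments. It performs $n^{O(1)}$ steps, with an absolute constant in the exponent, where a call to another procedure counts as one step. An object has \emph{overhead} $g$ over some given objects if it can be queried using calls nested at most $g$ deep, treating $G$ and the given objects as oracles.

Overheads add up under composition. An object with overhead $g$ over the input is queried in $n^{O(g)}$ time and $O(gk^5)=O(gn^\eps)$ space. Our goal is thus to keep the total overhead independent of $n$.

Undirected connectivity is in deterministic logarithmic space \cite{reingold}. Hence, for a subgraph given by a procedure, we can test whether two vertices are in the same component, and find the size of a component, with overhead $O(1)$.

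\subsection{Formal definition of estimators}

We need upper bounds on distances from which paths can be read off.

\begin{defn}
A function $f:V\to\{0,1,2,\dots\}\cup\{\infty\}$ is a \emph{labeling from $x$} if $f(x)=0$, and every $v\ne x$ with $f(v)<\infty$ has an incoming edge $uv$ with
\[
f(u)+w(uv)\le f(v).
\]
An \emph{estimator} is a function $\delta$ on $V\times V$ such that $\delta(x,\cdot)$ is a labeling from $x$, for every $x$. It has \emph{stretch $\beta$ on a path} $\pi$ from $x$ to $y$ if $\delta(x,y)\le\beta|\pi|$. The \emph{product} of two estimators is
\[
(\delta\star\delta')(x,y)=\min_{z\in V}\bigl(\delta(x,z)+\delta'(z,y)\bigr).
\]
\end{defn}

A \emph{forest} is a subgraph $F$ of $G$ made of disjoint rooted trees, with all edges directed away from the roots. It need not contain all the vertices, and it is represented by a procedure that tests membership and returns parents. The \emph{root path} of $v$ leads from the root of its tree to $v$. Its length is $\dep(v)$, and its vertices are the \emph{ancestors} of $v$. The \emph{depth} of $F$ is the maximum of $\dep(v)$.

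\begin{example}
Here are two estimators, both zero on the diagonal and infinite where not specified. The \emph{edge estimator} has $\omega(u,v)=w(uv)$ for each edge $uv$. The \emph{forest estimator} has $\tau_F(u,v)=\dep(v)-\dep(u)$ whenever $u$ is an ancestor of $v$ in $F$.
\end{example}

\begin{lemma}\label{lem:est}
The following hold.
\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item A labeling $f$ from $x$ satisfies $f(v)\ge d(x,v)$ for all $v$.
\item The pointwise minimum of estimators is an estimator.
\item If $f$ is a labeling from $x$, $\delta$ is an estimator, and $L\subseteq V$, then
\[
f'(v)=\min\Bigl(f(v),\ \min_{p\in L}\bigl(f(p)+\delta(p,v)\bigr)\Bigr)
\]
is a labeling from $x$. In particular, a product of estimators is an estimator, and it is at most each of its factors.
\item Let $\nu$ be an estimator, $R\subseteq V$, $\Lambda\ge0$, and $\ell(v)=\min_{\rho\in R}\nu(\rho,v)$. The vertices with $\ell(v)\le\Lambda$ are spanned by a forest with root set $R$ and depth at most $\Lambda$. It has overhead $O(1)$ over $\nu$ and $R$.
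\end{enumerate}
\end{lemma}

\begin{proof}
(A) Follow the promised edges backward from $v$. The label drops by at least the weight of each edge, so the walk ends at $x$ and has length at most $f(v)$.

(B) Use the edge promised by an estimator that attains the minimum.

(C) Let $v\neq x$ have $f'(v)<\infty$. If $f'(v)=f(v)$, use the edge promised by $f$, together with $f'\le f$. Otherwise $f'(v)=f(p)+\delta(p,v)$ for some $p\in L$ with $p\ne v$. The edge $uv$ promised by $\delta(p,\cdot)$ then satisfies
\[
f'(u)+w(uv)\le f(p)+\delta(p,u)+w(uv)\le f'(v).
\]
For products, take $L=V$ and recall that estimators vanish on the diagonal.

(D) As in (B), each $v\notin R$ with finite $\ell(v)$ has an edge $uv$ with $\ell(u)+w(uv)\le\ell(v)$. Let the parent of $v$ be the smallest such $u$. Then $\ell$ strictly decreases toward the roots, and $\dep(v)\le\ell(v)$.
\end{proof}

If $\delta$ has stretch $\beta$ on $\pi$, and $\delta'$ has stretch $\beta$ on a path $\pi'$ starting where $\pi$ ends, then $\delta\star\delta'$ has stretch $\beta$ on their concatenation. Either path may consist of a single vertex.

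Every finite value of an estimator constructed below is a sum of $O(k)$ values from the next level of calls. As the nesting depth is constant, all these values fit in $O(1)$ words.

\subsection{Hitting sets using pseudo-random samples}

The following standard fact is proved in Appendix~\ref{app:hit}.

\begin{lemma}\label{lem:hit}
Given a set $R\subseteq V$ and at most $n$ subsets of $R$, each of size $k$, there is a set $R^*\subseteq R$ that meets all of them, with $|R^*|\le34(\log_2n+1)|R|/k$. It has overhead $O(1)$ over the given sets.
\end{lemma}

\section{Decomposition by walls}
\label{sec:walls}

We extend the range of an estimator by a factor of $k$ at a time. In Sections~\ref{sec:construct}--\ref{sec:roots}, fix a scale $D\ge1$, and assume we are given an estimator $\sigma$ with stretch $\beta$ on all paths of length at most $D/k$, where
\[
1\le\beta\le2-h/k.
\]
We want an estimator with almost the same stretch on all paths of length at most $D$.

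\subsection{Construction}
\label{sec:construct}

Let $F$ be a forest, let $A$ be a set of at most $k$ of its roots, and let $H_A$ be the subgraph of $G$ induced by the vertices of their trees.

\begin{defn}
For a set $S$ of vertices of $H_A$, the \emph{walls} of $S$ are the root paths of its members, and $\anc(S)$ is the set of vertices on these walls. The \emph{cells} of $S$ are the components of $H_A-\anc(S)$.
\end{defn}

A wall may be long, but it is stored in one word. The next theorem is our only use of planarity.

\begin{theorem}[Lipton and Tarjan \cite{lt}; see Thorup \cite{thorup} for this form]\label{thm:lt}
Consider an undirected planar graph with a rooted spanning tree and non-negative vertex weights. There are three paths of the tree, starting at its root, whose removal leaves components of at most half the total weight each.
\end{theorem}

\begin{lemma}\label{lem:split}
Given $S$ and a cell $C$ of $S$, one can compute, with overhead $O(1)$ over $F$, a set $S'$ of $O(k\log k)$ vertices of $H_A$ such that every component of $C-\anc(S')$ has at most $|C|/k$ vertices.
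\end{lemma}

\begin{proof}
Scan the edges of $H_A$, and greedily pick at most $k-1$ of them that join the trees of $A$ into one undirected spanning tree $T_K$ for each component $K$ of $H_A$. Let $S_0$ consist of $A$ and the endpoints of the picked edges. Root each $T_K$ at a member of $A$.

The set $\anc(S_0)\cap K$ induces a subtree of $T_K$ that contains all the roots of $F$ in $K$. Consequently, for any $a\in K$, the path of $T_K$ from its root to $a$ lies in $\anc(S_0\cup\{a\})$.

Start with $S'=S_0$, and consider a component $C'$ of $C-\anc(S')$. It lies in some $K$. Apply Theorem~\ref{thm:lt} to $K$ and $T_K$, with weight one on $C'$ and zero elsewhere. By the above, there are three vertices whose addition to $S'$ breaks $C'$ into components of size at most $|C'|/2$. We find them by trying all triples.

In one phase, do this for each component that has more than $|C|/k$ vertices at the start of the phase. There are fewer than $k$ such components, and $\ceil{\log_2k}$ phases suffice.
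\end{proof}

\subsection{Walking through the cells}

A path may cross the walls a great many times, and we cannot afford a rounding error at each crossing. The estimator $\sigma$ lets us jump over all but $k$ of the crossings.

\begin{lemma}\label{lem:few}
Suppose that $F$ has depth at most $4hD$, and let $A$ be a set of at most $k$ of its roots. There is an estimator $\delta_A$, with overhead $O(h)$ over $F$ and $\sigma$, that has stretch $\beta+h/k$ on every path in $H_A$ of length at most $D$.
\end{lemma}

\begin{proof}
For $j=0,\dots,h$ and a set $S$, we define an estimator $\delta_{j,S}$ with the following property.
\begin{quote}
$(*)$ It has stretch $\beta+j/k$ on every path of length at most $D$ that lies in a cell of $S$ with at most $k^j$ vertices.
\end{quote}
Since $k^h\ge n$, we can then take $\delta_A=\delta_{h,\emptyset}$.

\smallskip\noindent\emph{The algorithm.}
We describe the labeling $\delta_{j,S}(x,\cdot)$. If $j=0$, or if $x$ is not in a cell of $S$ with at most $k^j$ vertices, it is zero at $x$ and infinite elsewhere. This satisfies $(*)$.

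Otherwise, let $C$ be the cell of $x$, compute $S'$ by Lemma~\ref{lem:split}, and set
\[
\lambda=\sigma\star\omega\star\delta_{j-1,S\cup S'}\star\omega,
\qquad \mu=\tau_F\star\lambda,
\qquad \theta=D/k^2 .
\]
Start with $f_0=\mu(x,\cdot)$, and do the following for $i=1,\dots,k$.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item For each wall of $S'$ and each integer $b$ with $|b|\le4hk^2$, find the vertex $p$ of this wall closest to its root that satisfies
\[
f_{i-1}(p)-\dep(p)\le b\theta,
\]
if there is one. Let $L_i$ be the set of these \emph{portals}. Store each portal $p$ together with the number $f_{i-1}(p)$.
\item Define $\displaystyle f_i(v)=\min\Bigl(f_{i-1}(v),\ \min_{p\in L_i}\bigl(f_{i-1}(p)+\mu(p,v)\bigr)\Bigr)$.
\end{enumerate}
The result is $\delta_{j,S}(x,\cdot)=f_k$. It is a labeling from $x$ by Lemma~\ref{lem:est}(C).

\smallskip\noindent\emph{Resources.}
We keep the portals of all $k$ iterations, which takes $O(k\cdot k\log k\cdot k^2)=O(k^5)$ words. The value $f_i(v)$ is the minimum of $\mu(x,v)$ and of terms of the form ``stored number plus $\mu(p,v)$''. Evaluating it therefore involves no recursion on $i$. Each value of $j$ adds $O(1)$ to the overhead and $O(k\log k)$ vertices to $S$.

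\smallskip\noindent\emph{Analysis.}
Let $\pi$ be a path in $C$ from $x$ to $y$ with $|\pi|\le D$, and put $\beta'=\beta+(j-1)/k$. We cut $\pi$ into segments. Let $x_0=x$. Given $x_i$, let $x_{i+1}$ be the first later vertex of $\pi$ that belongs to $\anc(S')$ and is more than $D/k$ away from $x_i$ along $\pi$. When there is no such vertex, put $r=i$ and $x_{r+1}=y$. Let $\pi_i$ be the segment from $x_i$ to $x_{i+1}$. The first $r$ segments are longer than $D/k$, so
\begin{equation}\label{eq:r}
r\le k\qquad\text{and}\qquad r\theta\le|\pi|/k .
\end{equation}

Consider the longest prefix of $\pi_i$ of length at most $D/k$. All later vertices of $\pi_i$, except possibly the last one, avoid $\anc(S')$. Thus $\pi_i$ consists of this prefix, an edge, a path in $C-\anc(S')$, and another edge, where some of these parts may be absent. The third part lies in a cell of $S\cup S'$ with at most $k^{j-1}$ vertices. By the assumption on $\sigma$ and by induction on $j$, the estimator $\lambda$ has stretch $\beta'$ on $\pi_i$.

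We claim that, for $i=0,\dots,r$,
\begin{equation}\label{eq:claim}
f_i(x_{i+1})\le\beta'\bigl(|\pi_0|+\dots+|\pi_i|\bigr)+i\theta .
\end{equation}
For $i=0$ this holds because $\mu\le\lambda$. For $i\ge1$, the vertex $q=x_i$ lies on a wall of $S'$, and by induction $f_{i-1}(q)\le\beta'D+k\theta\le2D$. Hence the integer
\[
b=\ceil{\bigl(f_{i-1}(q)-\dep(q)\bigr)/\theta}
\]
satisfies $|b|\le4hk^2$. As $q$ itself passes the test in step (i) for this wall and this $b$, the selected portal $p$ exists and is an ancestor of $q$. Therefore
\[
f_{i-1}(p)+\tau_F(p,q)=f_{i-1}(p)-\dep(p)+\dep(q)\le b\theta+\dep(q)\le f_{i-1}(q)+\theta .
\]
It follows that
\[
f_i(x_{i+1})\le f_{i-1}(p)+\tau_F(p,q)+\lambda(q,x_{i+1})\le f_{i-1}(q)+\theta+\beta'|\pi_i|,
\]
which proves \eqref{eq:claim}. Finally, \eqref{eq:r} gives
\[
f_k(y)\le f_r(y)\le\beta'|\pi|+r\theta\le(\beta+j/k)|\pi| . \qedhere
\]
\end{proof}

\subsection{Getting rid of the roots}
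\label{sec:roots}

Fix a source $s$. A forest \emph{covers} $s$ if it has $s$ as a root and contains every vertex $v$ with $d(s,v)\le D$. The other roots need not be reachable from $s$.

\begin{lemma}\label{lem:roots}
Let $F$ be a forest that covers $s$, has depth at most $\Lambda\le4hD$, and has root set $R$ with $|R|>k$. There is a forest $F'$ that covers $s$, has depth at most $\Lambda+2D$, and has at most $|R|/\sqrt k$ roots. It has overhead $O(h)$ over $F$ and $\sigma$.
\end{lemma}

\begin{proof}
For each vertex $v$ of $F$ we define a backward search, which maintains a set $A$ of roots. Initially $A$ contains only the root of the tree of $v$. While $|A|<k$, look for a vertex $x$ of $F$ outside $H_A$ such that
\begin{equation}\label{eq:test}
(\omega\star\delta_A)(x,v)\le2D,
\end{equation}
where $\delta_A$ is given by Lemma~\ref{lem:few}. If there is such a vertex, take the smallest one and add the root of its tree to $A$. Otherwise, stop. Let $A(v)$ be the final set. The search stores only $A$, so it can be rerun whenever $A(v)$ is needed.

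Let $\nu$ be the pointwise minimum of the estimators $\tau_F\star\omega\star\delta_A$, over all the sets $A$ that occur at any stage of any of these searches. We claim that
\begin{equation}\label{eq:near}
\nu(\rho,v)\le\Lambda+2D\qquad\text{for every }\rho\in A(v).
\end{equation}
For the initial root, $\nu(\rho,v)\le\tau_F(\rho,v)\le\Lambda$. For a root added because of $x$, combine $\tau_F(\rho,x)\le\Lambda$ with \eqref{eq:test}.

Next, we claim that
\begin{equation}\label{eq:alt}
d(s,v)\le D\quad\Longrightarrow\quad |A(v)|=k\ \text{ or }\ s\in A(v).
\end{equation}
Suppose that $d(s,v)\le D$, but $A=A(v)$ has fewer than $k$ elements and does not contain $s$. Since $s$ is a root, it is not in $H_A$. All vertices of a shortest path from $s$ to $v$ are in $F$, because $F$ covers $s$. Let $x$ be the last vertex of this path outside $H_A$. From $x$, the path consists of one edge followed by a path in $H_A$, and its length is at most $D$. By Lemma~\ref{lem:few},
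\[
(\omega\star\delta_A)(x,v)\le(\beta+h/k)D\le2D .
\]
So the search would not have stopped, a contradiction.

Apply Lemma~\ref{lem:hit} to those sets $A(v)$ that have size $k$, and let $R'=R^*\cup\{s\}$. Since $|R|>k$ and $n$ is large,
\[
|R'|\le(34\log_2n+35)\,|R|/k\le|R|/\sqrt k .
\]
By \eqref{eq:alt}, the set $R'$ meets $A(v)$ whenever $d(s,v)\le D$. By \eqref{eq:near}, each such $v$ has $\min_{\rho\in R'}\nu(\rho,v)\le\Lambda+2D$. Thus Lemma~\ref{lem:est}(D), applied to $\nu$, $R'$ and $\Lambda+2D$, gives the required forest. All of these steps together have overhead $O(1)$ over $F$ and the estimators $\delta_A$.
\end{proof}

\begin{lemma}\label{lem:scale}
There is an estimator $\sigma'$, with overhead $O(h^2)$ over $\sigma$, that has stretch $\beta+h/k$ on all paths of length at most $D$.
\end{lemma}

\begin{proof}
We define $\sigma'(s,\cdot)$ separately for each $s$. The forest in which every vertex is a root covers $s$ and has depth zero. Apply Lemma~\ref{lem:roots} repeatedly, until at most $k$ roots remain. Since $n\le k^h$, this takes fewer than $2h$ rounds, so the depth never exceeds $4hD$.

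Let $A$ be the set of all roots of the final forest. This forest covers $s$, so every path from $s$ of length at most $D$ lies in $H_A$. Set $\sigma'(s,\cdot)=\delta_A(s,\cdot)$, using Lemma~\ref{lem:few}.
\end{proof}

\subsection{The result}
\label{sec:approx}

From now on, zero weights are allowed.

\begin{theorem}\label{thm:approx}
For a directed planar graph with non-negative, polynomially bounded integer weights, there is a function $\tilde d$, with overhead $O(h^3)$, whose finite values are integers and which satisfies
\[
d(u,v)\le\tilde d(u,v)\le\bigl(1+O(h^2/k)\bigr)\,d(u,v)\qquad\text{for all }u,v.
\]
\end{theorem}

\begin{proof}
Use the positive weights $w'=nk\,w+1$. Their distances satisfy $nk\,d\le d'\le nk\,d+n$. The edge estimator has stretch one on all paths of $w'$-length at most one. Starting from it, apply Lemma~\ref{lem:scale} with $D=k,k^2,k^3,\dots$. After $O(h)$ applications, $D$ exceeds all finite distances. The stretch is then $1+\eta$ with $\eta=O(h^2/k)$. In particular, the requirement $\beta\le2-h/k$ holds throughout.

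Let $\sigma$ be the last estimator, and put $\tilde d=\floor{\sigma/(nk)}$. By Lemma~\ref{lem:est}(A) and the stretch bound,
\[
d\le\tilde d\le(1+\eta)(d+1/k).
\]
If $d=0$, the right side is less than one, so $\tilde d=0$. Otherwise, it is at most $(1+\eta)(1+1/k)\,d$.
\end{proof}

\section{Shortest paths in $n^\eps$ space}
\label{sec:exact}

Put $m=\floor{k^{1/4}}$. For large $n$, Theorem~\ref{thm:approx} gives
\[
d\le\tilde d\le(1+m^{-3})\,d .
\]
Fix the source $s$, and let $U$ be the set of vertices reachable from it. These are the vertices with finite $\tilde d(s,v)$. Let $\Delta=\max_{v\in U}d(s,v)$.

\subsection{From approximate distances to a potential}

Approximate distances may violate the triangle inequality, so they cannot be used for reweighting as they are. A constant number of min-plus products repairs this.

\begin{lemma}\label{lem:potential}
There is an integer function $\phi$ on $U$, with overhead $O(h^3)$, such that
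\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item $\phi\ge0$, $\phi(s)=0$, and $\phi(v)\le\phi(u)+w(uv)$ for every edge $uv$ with $u\in U$, and
\item $0\le d(s,v)-\phi(v)\le\Delta/\sqrt m+1$ for every $v\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $J=O(h)$ with $m^J\ge\Delta$. For large $n$ we have $J\le\sqrt m$. Let $\alpha_j=1+j/m$, which is at most $2$ for $j\le J$. Put $\psi_0=\tilde d(s,\cdot)$ and $\psi_0^*=d(s,\cdot)$. For $j=1,\dots,J$, define
\[
\psi_j(v)=\min_{u\in U}\bigl(\psi_{j-1}(u)+\alpha_j\,\tilde d(u,v)\bigr),
\qquad
\psi_j^*(v)=\min_{u\in U}\bigl(\psi_{j-1}(u)+\alpha_j\,d(u,v)\bigr).
\]
The algorithm evaluates only the functions $\psi_j$, and $\psi_J$ has overhead $O(J)$ over $\tilde d$. The triangle inequality and induction give $d(s,\cdot)\le\psi_j^*\le\psi_j$ and $\psi_j(s)=0$, as well as
\begin{equation}\label{eq:lip}
\psi_j^*(v)\le\psi_j^*(u)+\alpha_j\,d(u,v)\qquad\text{for all }u,v\in U.
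\end{equation}

We claim that $\psi_j-\psi_j^*\le e_j$, where $e_j=\Delta/m^{j+3}$. This is clear for $j=0$. For $j\ge1$, let $u$ attain the minimum that defines $\psi_j^*(v)$. Comparing with the choice $u=v$, and then using the induction hypothesis and \eqref{eq:lip}, we get
\begin{align*}
\psi_{j-1}(u)+\alpha_j\,d(u,v)
&\le\psi_{j-1}(v)\le\psi_{j-1}^*(v)+e_{j-1}\\
&\le\psi_{j-1}(u)+\alpha_{j-1}\,d(u,v)+e_{j-1}.
\end{align*}
Hence $d(u,v)\le m\,e_{j-1}$. Using the same $u$ in the definition of $\psi_j(v)$,
\[
\psi_j(v)-\psi_j^*(v)\le\alpha_j\,m^{-3}\,d(u,v)\le2e_{j-1}/m^2\le e_j ,
\]
as claimed.

Now $e_J<1/m$, while all values of $\psi_J$ and $\psi_J^*$ are integer multiples of $1/m$. So $\psi_J=\psi_J^*$. Set $\phi=\floor{\psi_J/\alpha_J}$. Since the weights are integers, \eqref{eq:lip} implies (A), and (A) implies $\phi(v)\le d(s,v)$. Finally,
\[
d(s,v)-\phi(v)\le d(s,v)\,(1-1/\alpha_J)+1\le\Delta J/m+1\le\Delta/\sqrt m+1 . \qedhere
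\]
\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1]$ and $c>0$. Given a directed planar graph with $n$ vertices and integer weights in $[0,n^c]$, stored in read-only memory, and two vertices $s$ and $t$, one can compute the exact distance from $s$ to $t$, and output a shortest path if $t$ is reachable. The algorithm is deterministic, runs in $n^{O(1/\eps^4)}$ time, and uses $O(n^\eps)$ space.
\end{theorem}

\begin{proof}
Ignore all edges whose tail is not in $U$. Take $\phi$ from Lemma~\ref{lem:potential}, and replace each weight $w(uv)$ by
\[
w(uv)+\phi(u)-\phi(v).
\]
The new weights are non-negative integers, and the graph is still planar. The new distance from $s$ to $v$ is $d(s,v)-\phi(v)$, so $\Delta$ is replaced by at most $\Delta/\sqrt m+1$.

Repeat this, each time on the reweighted graph. Let $\Phi$ be the sum of the potentials used so far. It always lies between zero and the original $d(s,\cdot)\le n^{c+1}$. Hence all weights remain at most $n^c+n^{c+1}$. After $i$ rounds, the largest distance from $s$ is at most $n^{c+1}m^{-i/2}+2$, and this is at most $3$ for some $i=O(h)$.

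At that point $\tilde d(s,t)$ is exact, because it is an integer and its error is at most $3m^{-3}<1$. Adding $\Phi(t)$ gives the original distance. The total overhead is $O(h)\cdot O(h^3)=O(1/\eps^4)$, which yields the stated time and space.

To output a path, use the positive weights $w'=nw+1$, and let $d'$ denote their distances. A simple path has fewer than $n$ edges, so a shortest path for $w'$ is also shortest for $w$. Starting at $u=s$, repeatedly output and follow an edge $uv$ with $w'(uv)+d'(v,t)=d'(u,t)$, until $t$ is reached. This takes polynomially many distance computations, which reuse the same space.
\end{proof}

\begin{remark}\label{rem:implicit}
The algorithm needs no embedding, and it accesses the graph only through edge queries. The graph may therefore be given by any procedure that runs in polynomial time and $O(n^\eps)$ space.
\end{remark}

\subsection{Polygons with holes, and edit distance}

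\begin{theorem}\label{thm:polygon}
Fix $\eps>0$ and $c>0$. Let $P$ be a polygon with holes that has $n$ vertices and is stored in read-only memory, and let $s,t\in P$. One can output a polygonal path in $P$ from $s$ to $t$ whose length is at most $1+n^{-c}$ times the length $\OPT$ of the shortest such path. The algorithm is deterministic, runs in polynomial time, and uses $O(n^\eps)$ space.
\end{theorem}

\begin{proof}
Assume that $c$ is an integer and $s\ne t$. Consider the arrangement of all lines through two of the following points: the vertices of $P$, $s$, and $t$. Each of these points is a vertex of the arrangement, and the boundary of $P$ is a union of arrangement edges. So a bounded edge lies in $P$ if and only if its midpoint does.

Let $\Gamma$ be the plane graph formed by the edges that lie in $P$. The shortest path in $P$ bends only at vertices of $P$, so it is a simple path $\pi^*$ of $\Gamma$. Conversely, every path of $\Gamma$ lies in $P$.

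Name each arrangement vertex by the lexicographically first quadruple of points that defines it, and treat the remaining quadruples as isolated vertices. Then $\Gamma$ has $N=(n+2)^4$ vertices. Two arrangement vertices are adjacent if they lie on a common line of the arrangement, no other vertex lies between them, and their midpoint is in $P$. All of this can be tested by brute force in polynomial time and $O(1)$ space.

Let $b$ be the smallest edge length such that $s$ and $t$ are connected by edges of length at most $b$. An edge of this length is found by trying all edges and testing undirected connectivity. We have $b\le\OPT\le Nb$. Discard the edges longer than $Nb$, none of which is on $\pi^*$. Put $\theta=b/(Nn^c)$, and give each remaining edge $e$, in both directions, the weight
\[
w(e)=\ceil{|e|/\theta}\le N^2n^c .
\]
This integer can be found by comparing squared lengths.

Apply Theorem~\ref{thm:main} and Remark~\ref{rem:implicit}, with $\min(\eps,1)/4$ in place of $\eps$. The resulting path $\pi$ has Euclidean length at most
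\[
\theta\,w(\pi)\le\theta\,w(\pi^*)\le\OPT+N\theta\le(1+n^{-c})\,\OPT . \qedhere
\]
\end{proof}

\begin{corollary}\label{cor:edit}
For any fixed $\eps>0$, the edit distance and a longest common subsequence of two strings of length at most $n$ can be computed exactly, in deterministic polynomial time and $O(n^\eps)$ space.
\end{corollary}

\begin{proof}
The edit distance is the distance between opposite corners of the alignment grid. Horizontal and vertical edges have weight one. Each square has a single diagonal, of weight zero if the corresponding characters agree and one otherwise. This directed graph is planar, has $O(n^2)$ vertices, and its edges can be read from the strings. If the diagonals of weight one are deleted, the diagonals on a shortest path spell a longest common subsequence. In both cases, apply Theorem~\ref{thm:main} with $\min(\eps,1)/2$ in place of $\eps$.
\end{proof}

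\section{Epilogue}

The argument had three parts:
\begin{enumerate}[label=(\Alph*),itemsep=0pt]
\item If a planar graph is spanned by a shallow forest with few roots, then its distances can be approximated in little space.
\item Applying (A) to a few trees at a time constructs such a forest, for any directed planar graph, in a constant number of rounds.
\item The approximation is accurate enough that a constant number of reweightings makes it exact.
\end{enumerate}
Two limitations remain. Each reweighting gains only $O(\log n)$ bits of precision. This is why Theorem~\ref{thm:polygon} is not exact, and we do not know how to handle arbitrary real lengths exactly within the same bounds. Also, each level of recomputation multiplies the running time by a polynomial, so $\eps$ has to be fixed. The main question left open is whether planar shortest paths, or even directed planar reachability, can be computed in polynomial time and polylogarithmic space.

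\appendix
\section{Hitting sets from pairwise independence}
\label{app:hit}

\noindent\textbf{Restatement of Lemma~\ref{lem:hit}.}
\emph{Given a set $R\subseteq V$ and at most $n$ subsets of $R$, each of size $k$, there is a set $R^*\subseteq R$ that meets all of them, with $|R^*|\le34(\log_2n+1)|R|/k$. It has overhead $O(1)$ over the given sets.}

\begin{proof}
Find a prime $p$ with $n<p\le2n$ by trial division. For $a,b\in\mathbb Z_p$, let
\[
R_{a,b}=\bigl\{\rho\in R:\ (a\rho+b)\bmod p<\ceil{16p/k}\bigr\}.
\]
For uniformly random $a$ and $b$, the events $\rho\in R_{a,b}$ are pairwise independent. They have a common probability between $16/k$ and $17/k$.

The number of sampled elements in a fixed set of size $k$ thus has expectation at least $16$, and its variance is at most its expectation. By Chebyshev's inequality, the set is missed with probability at most $1/16$. By Markov's inequality, more than half the sets of any given family are missed with probability at most $1/8$. Also by Markov's inequality, $|R_{a,b}|>34|R|/k$ with probability at most $1/2$.

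Hence some pair $(a,b)$ gives a sample of size at most $34|R|/k$ that meets at least half of the sets not met so far. Find the first such pair by enumeration, store it, and repeat. After at most $\floor{\log_2n}+1$ rounds, every set is met. Let $R^*$ be the union of the samples. Membership in $R^*$ is decided from $R$ and the $O(\log n)$ stored pairs.
\end{proof}

\end{document}
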